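\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\up}[1]{\lceil #1\rceil}
\newcommand{\down}[1]{\lfloor #1\rfloor}

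\begin{document}

\title{Uniform formulas for $F$-jumping exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $F$-jumping exponents and critical exponents of all ideals generated in bounded degree, in a fixed number of variables and in every characteristic $p>0$, are given up to integers by finitely many rational functions of $p$.
For an isolated hypersurface singularity in characteristic zero, we show that the test ideals of the reductions are computed by finitely many Cartier maps on the cohomology of the Milnor fibration.
When the monodromy is multiplicity-free, the test ideals and their jumps are determined by the class of $p$ modulo a fixed integer, through an explicit rule, and they agree with the multiplier ideals when this class is $1$.
\end{abstract}

\maketitle

\section{Introduction}

An ideal $\fa$ of a polynomial ring of characteristic $p>0$ has two associated descending families of ideals: the test ideals $\tau(\fa^t)$ and the Frobenius powers $\fa^{[t]}$ of \cite{HTW1}.
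The parameters at which they change are the \emph{$F$-jumping exponents} and the \emph{critical exponents} of $\fa$.
In \cite{HTW2}, Hern\'andez, Teixeira, and Witt computed the Frobenius powers of two classes of monomial ideals.
They found that the critical exponents are rational functions of $p$ that depend only on the class of $p$ modulo a fixed integer.
They deduced the same behavior for the $F$-jumping exponents of diagonal polynomials.
For those polynomials they also verified the conjecture \cite[Conjecture~1.2]{MS} that test ideals and multiplier ideals agree at all parameters for infinitely many primes.

Musta\c{t}\u{a}, Takagi, and Watanabe had asked when formulas of this kind exist \cite[Problems~3.7, 3.8, and~3.10]{MTW}.
They do not always exist, as the cone over an elliptic curve shows, and \cite{HTW2} ends by suggesting that they should not be expected for homogeneous polynomials in general.
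Our first result says that the failure is always finite. It requires no hypothesis on the ideal, the field, or the prime.

\begin{thmintro}[cf.\ Theorem~\ref{finite: T}]\label{A}
For all $n$ and $d$ there is a finite set $\mathcal R\subseteq\QQ(z)$ with the following property.
Let $\kk$ be an $F$-finite field of any characteristic $p>0$, and let $\fa\subseteq\kk[x_1,\ldots,x_n]$ be a nonzero ideal generated in degrees at most $d$.
Then every $F$-jumping exponent and every critical exponent of $\fa$ differs by an integer from $\rho(p)$, for some $\rho\in\mathcal R$.
\end{thmintro}

In particular, the number of $F$-pure thresholds of polynomials of degree $d$ in $n$ variables is bounded independently of $p$.
For the reductions of a fixed polynomial, the formulas are assembled from classical invariants.

\begin{thmintro}[cf.\ Theorem~\ref{digits: T}]\label{B}
Let $f\in\QQ[x_1,\ldots,x_n]$ have degree $d\geq1$. If $p\gg0$, then every $F$-jumping exponent in $(0,1]$ of the reduction of $f$ has a base $p$ expansion
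\[
\sum_{e\geq1}\frac{\alpha_ep-\beta_e}{p^e},
\]
where each $\alpha_e$ is a jumping number of $f$ and each $-\beta_e$ is a root of its Bernstein--Sato polynomial.
The sequence $(\alpha_e,\beta_e)$ is eventually periodic, and its preperiod and period add up to at most $\binom{n+d}{n}$.
\end{thmintro}

For an isolated singularity we can say what selects the formula.
We attach to $f$ finite-dimensional vector spaces $H_\gamma$, indexed by the eigenvalues of the monodromy, and $W_\alpha$, indexed by the jumping numbers.
These are defined in characteristic zero.

\begin{thmintro}[cf.\ Theorem~\ref{structure: T}]\label{C}
Suppose that $f$ has an isolated singularity at the origin. For $p\gg0$, the Cartier operator induces surjections $H_{p\alpha}\to W_\alpha$ between the reductions of these spaces.
These finitely many maps determine all test ideals of the reduction of $f$ at the origin.
\end{thmintro}

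A surjection between lines is determined up to a scalar, and the scalar has no effect on the test ideals.
This gives an answer to the three problems cited above.

\begin{thmintro}[cf.\ Theorems~\ref{uniform: T} and~\ref{multiplier: T}]\label{D}
Suppose that $f$ has an isolated singularity at the origin and is fixed by a finite group $\Gamma$ of diagonal matrices, possibly trivial.
Suppose that on each $\Gamma$-eigenspace of the vanishing cohomology, the monodromy has a single Jordan block for each of its eigenvalues.
Then there is an integer $N$ such that the following hold at the origin for $p\gg0$.
\begin{enumerate}
\item The test ideals with parameter in $[0,1)$ are the reductions of a chain of ideals that depends only on $p$ modulo $N$.
\item The $F$-jumping exponents in $(0,1]$ are the values at $p$ of explicit rational functions that depend only on $p$ modulo $N$.
\item If $p\equiv1\bmod N$, then $\tau(f^t)$ is the reduction of the multiplier ideal $\J(f^t)$ for every $t\geq0$.
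\end{enumerate}
\end{thmintro}

Every diagonal polynomial satisfies the hypothesis, and in that case our rule returns the formulas of \cite{HTW2}.
The hypothesis involves no genericity of the coefficients.
It holds for every plane branch with one Puiseux pair, for every deformation of $x_1^{d_1}+\cdots+x_n^{d_n}$ by terms of higher weight when the $d_i$ are pairwise coprime, and for some Newton degenerate singularities; see Section~\ref{examples: SS}.

The closest precedents for Theorems~\ref{A} and~\ref{B} are the lists of possible $F$-pure thresholds of (quasi-)homogeneous isolated singularities in \cite{BS,HNWZ}, the treatment of monomial ideals in \cite{BuMS}, and the estimates for the distance between jumping numbers and $F$-jumping exponents in \cite{MZ,Mu2}.
Two known ideas enter our proofs: the congruence of \cite[Section~3]{MTW} between thresholds and roots of Bernstein--Sato polynomials, and the degree bound and pigeonhole argument used in \cite{BMS} to prove rationality in a fixed characteristic.
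The $D$-modules behind the spaces $H_\gamma$ were studied for quasi-homogeneous singularities in \cite{BiS}.

We do not prove the conjecture of \cite{MS} in general.
Theorem~\ref{A} leaves open which formula occurs at a given prime, and Remark~\ref{elliptic: R} shows that this is an arithmetic question.

\subsubsection*{Setting and conventions}

Fields of characteristic $p$ are $F$-finite, and $\partial_i=\partial/\partial x_i$.
Finitely many objects over $\CC$ are defined over a finitely generated subring $\Lambda\subseteq\CC$, which we enlarge when needed.
We reduce them modulo maximal ideals $\fp$ of $\Lambda$, write $p$ for the characteristic of $\Lambda/\fp$, and use the same symbol for an object and its reduction.
A statement holds \emph{for almost all $\fp$} if it holds on a dense open subset of $\operatorname{Spec}\Lambda$.
Such a subset has closed points over all large primes, so for a polynomial over $\QQ$ our results apply to all $p\gg0$.

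\section{Test ideals and Frobenius roots}

Let $S=\kk[x_1,\ldots,x_n]$, where $\kk$ has characteristic $p$.
The Frobenius root $\fb^{[1/p^e]}$ of an ideal $\fb$ is the smallest ideal $J$ with $\fb\subseteq J^{[p^e]}$.
The test ideal $\tau(\fa^t)$ equals $(\fa^{\up{tp^e}})^{[1/p^e]}$ for $e\gg0$.
It is non-increasing and right-constant in $t$, and it commutes with localization.

Suppose that $\fa\neq0$ is generated by $r$ polynomials of degree at most $d$.
We use the following facts from \cite{BMS}:
\begin{gather}
\fa^{\up t}\subseteq\tau(\fa^t)\quad\text{and}\quad\tau(\fa^{t/p})=\tau(\fa^t)^{[1/p]},\label{root: e}\\
\tau(\fa^t)=\fa\cdot\tau(\fa^{t-1})\quad\text{if } t\geq r,\label{skoda: e}\\
\tau(\fa^t)\text{ is generated in degrees at most } td.\label{degree: e}
\end{gather}
For a nonzero polynomial $f$, an integer $a\geq0$, and $t\geq0$, the first two give
\begin{equation}\label{recursion: e}
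\tau\big(f^{(a+t)/p}\big)=\big(f^a\,\tau(f^t)\big)^{[1/p]}.
\end{equation}

\begin{lemma}\label{dynamics: L}
If $\lambda$ is an $F$-jumping exponent of $\fa$, then so is $p\lambda$, and so is $\lambda-1$ when $\lambda>r$.
There are at most $\binom{n+rd}{n}$ such exponents in $(0,r]$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{root: e} and \eqref{skoda: e}.
By \eqref{degree: e}, the space of polynomials of degree at most $rd$ in $\tau(\fa^t)$ shrinks at each $F$-jumping exponent in $(0,r]$.
\end{proof}

We need two properties of Frobenius powers \cite[Corollaries~3.17 and~5.7]{HTW1}.
First, $\fa^{[t]}=\fa^{[\down t]}\fa^{[t-\down t]}$.
Second, if $\fa=\langle h_1,\ldots,h_r\rangle$ and $g=\sum y_ih_i$ is regarded as a polynomial over $\kk(y_1,\ldots,y_r)$, then $\tau(g^t)$ is the extension of $\fa^{[t]}$ for $0<t<1$.
So the fractional part of a non-integral critical exponent of $\fa$ is an $F$-jumping exponent of $g$.

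When $\kk$ is perfect, the \emph{Cartier operator} $C\colon S\to S$ is the additive map sending $c\,x^v$ to $c^{1/p}x^{u}$ if $v_i+1=p(u_i+1)$ for all $i$, and to zero if there is no such $u$.
It extends to localizations of $S$, and $C(\fb)=\fb^{[1/p]}$ for every ideal $\fb$.
It vanishes on all partial derivatives.
Integration by parts therefore gives
\begin{equation}\label{parts: e}
C\big(S\cdot P(h)\big)\subseteq C(S\cdot h)
\end{equation}
for every $h\in S$ and every operator $P\in S\langle\partial_1,\ldots,\partial_n\rangle$.

\section{An ideal of bounded degree}

Every nonzero polynomial $g$ over a field of characteristic zero satisfies an equation $b_g(s)g^s=P(s)g^{s+1}$, where $P(s)$ is a differential operator with polynomial coefficients.
The Bernstein--Sato polynomial $b_g$ is monic, and its roots are negative rational numbers \cite{Ka}.
A single equation of this type serves for all polynomials of bounded degree in large characteristic.

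\begin{lemma}\label{uniform b: L}
For all $m$ and $k$ there are an integer $p_0$ and a monic $b\in\QQ[s]$ with negative rational roots, with the following property.
If $g$ is a nonzero polynomial of degree at most $k$ in $m$ variables over a field of characteristic $p>p_0$, and $a\geq0$ is an integer, then $b(a)g^a=P(g^{a+1})$ for some element $P$ of the Weyl algebra over that field.
\end{lemma}

\begin{proof}
Such polynomials are the field-valued points of an affine space over $\ZZ$.
We argue by noetherian induction on its integral closed subschemes $\operatorname{Spec}A$.
If $A$ has positive characteristic, we increase $p_0$.
If the universal polynomial vanishes over $A$, there is nothing to prove.
Otherwise, the Bernstein--Sato equation over the fraction field of $A$ has coefficients in $A[1/h]$ for some $h\neq0$.
After setting $s=a$, it specializes to every point of $\operatorname{Spec}A[1/h]$.
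The induction handles the components of $\operatorname{Spec}A/\langle h\rangle$.
We take $b$ to be the product of the finitely many polynomials obtained, and $p_0$ larger than the denominators of its roots.
\end{proof}

\begin{setup}\label{bounded: setup}
Fix $n$ and $d$, and set $r=\binom{n+d}{n}$.
Let $\kk$ be a field of any characteristic $p>0$, and let $\fa\subseteq S=\kk[x_1,\ldots,x_n]$ be a nonzero ideal generated in degrees at most $d$.
Note that $\fa$ has $r$ generators of degree at most $d$.
\end{setup}

\begin{proposition}\label{step: P}
There is a finite set $\mathcal L\subseteq\QQ[z]$ of polynomials of degree at most one, depending only on $n$ and $d$, with the following property.
For every $F$-jumping exponent $\lambda\in(0,r]$ of $\fa$, there is an $L\in\mathcal L$ such that $L(p)$ is an integer and $p\lambda-L(p)$ is an $F$-jumping exponent of $\fa$ in $(0,r]$.
\end{proposition}

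\begin{proof}
Set $\delta=\max\{0,\up{p\lambda}-r\}$.
By Lemma~\ref{dynamics: L}, $p\lambda-\delta$ is an $F$-jumping exponent in $(0,r]$.
We must write $\delta$ as $L(p)$.

For $t$ slightly less than $\lambda$, \eqref{skoda: e} gives $\tau(\fa^{pt})\subseteq\fa^\delta$.
By \eqref{root: e},
\[
(\fa^\delta)^{[1/p]}\supseteq\tau(\fa^t)\supsetneq\tau(\fa^\lambda)\supseteq(\fa^{\delta+r})^{[1/p]}.
\]
Hence $(\fa^u)^{[1/p]}\neq(\fa^{u+1})^{[1/p]}$ for some integer $u$ with $\delta\leq u<\delta+r\leq rp$.
Set $\fb=\fa^{r+1}$ and $a=\down{u/(r+1)}$. Then
\begin{equation}\label{jump: e}
0\leq a<p,\qquad|\delta-(r+1)a|\leq r,\qquad(\fb^a)^{[1/p]}\neq(\fb^{a+1})^{[1/p]}.
\end{equation}

Choose generators $h_1,\ldots,h_l$ of $\fb$ whose number and degrees are bounded in terms of $n$ and $d$.
As in \cite{HTW1,Mu1}, consider $g=\sum y_ih_i\in S[y_1,\ldots,y_l]$.
Let $b$ and $p_0$ be provided by Lemma~\ref{uniform b: L} for polynomials of this size.
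Let $N$ be a common denominator of the roots of $b$.
We may assume that $p_0$ exceeds $N$ and the absolute values of these roots.
If $p\leq p_0$, then $0\leq\delta\leq rp_0$, and we include these constants in $\mathcal L$.

Suppose that $p>p_0$. We claim that $b(a)=0$ in $\kk$.
Set $J=(\fb^{a+1})^{[1/p]}$.
The ideal $J^{[p]}S[y]$ contains $g^{a+1}$ and is stable under all partial derivatives.
If $b(a)\neq0$, it therefore contains $g^a$.
The coefficients of $g^a$, as a polynomial in $y$, are the products of $a$ of the $h_i$, multiplied by multinomial coefficients.
These are nonzero because $a<p$.
So $\fb^a\subseteq J^{[p]}$, which contradicts \eqref{jump: e}.

The claim says that $p$ divides the positive integer $N(a+\beta)$ for some root $-\beta$ of $b$.
As $a+\beta<2p$, we get $a=jp/N-\beta$ with $0<j<2N$. By \eqref{jump: e},
\[
\delta=(r+1)\Big(\frac jN\,p-\beta\Big)+i
\]
for an integer $i$ with $|i|\leq r$.
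There are finitely many choices of $j$, $\beta$, and $i$.
\end{proof}

\begin{theorem}\label{finite: T}
There is a finite set $\mathcal R\subseteq\QQ(z)$, depending only on $n$ and $d$, such that in the context of Setup~\ref{bounded: setup} every $F$-jumping exponent of $\fa$ in $(0,r]$ equals $\rho(p)$ for some $\rho\in\mathcal R$.
Every $F$-jumping exponent and every critical exponent of $\fa$ differs by an integer from such a value.
\end{theorem}

\begin{proof}
Let $\lambda=\lambda_0\in(0,r]$ be an $F$-jumping exponent.
Proposition~\ref{step: P} produces $F$-jumping exponents $\lambda_e=p\lambda_{e-1}-L_e(p)$ in $(0,r]$, with $L_e\in\mathcal L$.
If $P_e=\sum_{i=1}^eL_i\,z^{e-i}$, then
\begin{equation}\label{orbit: e}
p^e\lambda=P_e(p)+\lambda_e.
\end{equation}
By Lemma~\ref{dynamics: L}, we have $\lambda_i=\lambda_j$ for some $0\leq i<j\leq\binom{n+rd}{n}$.
So $\lambda$ is the value at $p$ of
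\[
\frac{P_j(z)-P_i(z)}{z^j-z^i}.
\]
Only finitely many rational functions arise in this way.
Let $\mathcal R$ consist of these and the constant $1$.

Larger $F$-jumping exponents are integer translates of those in $(0,r]$, by Lemma~\ref{dynamics: L}.
The fractional part of a non-integral critical exponent is an $F$-jumping exponent of a polynomial of degree at most $d$ in $n$ variables over another field of characteristic $p$, so it is covered as well.
\end{proof}

For a proper ideal $\fb\supseteq\fa$, let $\nu(\fa,\fb,p^e)$ be the largest $m$ with $\fa^m\not\subseteq\fb^{[p^e]}$.

\begin{corollary}
Fix $n$ and $d$.
\begin{enumerate}
\item The number of $F$-pure thresholds of ideals as in Setup~\ref{bounded: setup} is bounded independently of $p$. The union of these sets over all $p$ has finitely many accumulation points.
\item For each $e$ there is a finite set of polynomials of degree at most $e$ such that $\nu(\fa,\fb,p^e)$ is the value at $p$ of one of them, for all $p$, $\fa$, and $\fb\supseteq\fa$.
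\end{enumerate}
\end{corollary}

\begin{proof}
An $F$-pure threshold is an $F$-jumping exponent in $(0,r]$, and each $\rho\in\mathcal R$ has a finite limit at infinity. This gives (1).
For (2), write $\nu=\nu(\fa,\fb,p^e)$.
The $F$-threshold $\lambda$ of $\fa$ with respect to $\fb$ is an $F$-jumping exponent in $(0,r]$, and $\nu\leq p^e\lambda\leq\nu+r$ \cite{BMS}.
By \eqref{orbit: e}, $\nu-P_e(p)$ is an integer of absolute value at most $r$.
\end{proof}

\section{A hypersurface in characteristic zero}

\begin{setup}\label{hypersurface: setup}
Fix $f\in\CC[x_1,\ldots,x_n]$ of degree $d\geq1$.
Let $N$ be a common denominator of the roots of $b_f$ and the jumping numbers of $f$.
Let $B$ be an integer larger than the absolute values of the roots of $b_f$.
Set $\mathcal A=\{1/N,2/N,\ldots,1\}$, and for $\alpha\in\mathcal A$ set
\[
\J_\alpha^+=\J(f^{\alpha-1/N}).
\]
Thus $\J(f^t)=\J^+_\alpha$ for $\alpha-1/N\leq t<\alpha$.
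\end{setup}

For each \emph{fixed} $t$, we have $\tau(f^t)=\J(f^t)$ for almost all $\fp$ \cite[Theorem~6.8]{HY}.
We apply this to the finitely many $t\in\frac1{2N}\ZZ\cap[0,2]$ without further comment.

Reducing the Bernstein--Sato equation and using \eqref{recursion: e} and \eqref{parts: e}, we see that the following holds for almost all $\fp$ and all integers $0\leq a<p$:
\begin{equation}\label{congruence: e}
\tau(f^{a/p})\neq\tau(f^{(a+1)/p})\ \Longrightarrow\ a=\alpha p-\beta\ \text{ with }\alpha\in\mathcal A\text{ and }b_f(-\beta)=0.
\end{equation}
Indeed, $p$ must divide $N(a+\beta)$ for some root $-\beta$, and $0<(a+\beta)/p<1+1/N$ when $p$ is large.

\begin{theorem}\label{digits: T}
For almost all $\fp$, every $F$-jumping exponent $\lambda\in(0,1]$ of $f$ has the form
\[
\lambda=\sum_{e\geq1}\frac{\alpha_ep-\beta_e}{p^e},
\]
where $\alpha_e\in(0,1]$ is a jumping number of $f$, $-\beta_e$ is a root of $b_f$, and $\alpha_ep-\beta_e$ is an integer in $[0,p)$.
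The sequence $(\alpha_e,\beta_e)$ is eventually periodic, and its preperiod and period add up to at most $\binom{n+d}{n}$.
\end{theorem}

\begin{proof}
Set $\lambda_0=\lambda$, $a_e=\up{p\lambda_{e-1}}-1$, and $\lambda_e=p\lambda_{e-1}-a_e$, so that $\lambda=\sum a_e/p^e$.
By Lemma~\ref{dynamics: L}, applied with $r=1$, each $\lambda_e$ is an $F$-jumping exponent in $(0,1]$, and two of $\lambda_0,\ldots,\lambda_{\binom{n+d}{n}}$ coincide.

Since $a_e/p<\lambda_{e-1}\leq(a_e+1)/p$, \eqref{congruence: e} shows that $a_e=\alpha_ep-\beta_e$.
For large $p$, the pair $(\alpha_e,\beta_e)$ is determined by $a_e$.
If $\alpha_e$ were not a jumping number, then $\tau(f^t)$ would be constant for $|t-\alpha_e|\leq1/(2N)$.
This is impossible, because $\lambda_{e-1}$ lies in the interior of that interval when $p$ is large.
\end{proof}

Estimates of the following kind appear in \cite{MZ,Mu2}.

\begin{lemma}\label{plateau: L}
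For almost all $\fp$ and every $\alpha\in\mathcal A$, we have $\tau(f^t)=\J_\alpha^+$ whenever $\alpha-1/N\leq t\leq\alpha-B/p$.
\end{lemma}

\begin{proof}
The equality holds at $t=\alpha-1/N$ and at $t=\alpha-1/(2N)$, hence in between.
No integer $a$ with $(\alpha-1/N)p\leq a\leq\alpha p-B$ has the form in \eqref{congruence: e}.
So $\tau(f^{a/p})=\tau(f^{(a+1)/p})$ for all such $a$, and the lemma follows.
\end{proof}

\begin{remark}\label{reduction: R}
Consider an identity among finitely many expressions $P(hf^{-\beta})$, where the $P$ are differential operators and the $\beta$ lie in one class of $\frac1N\ZZ/\ZZ$.
Suppose that $\alpha\in\mathcal A$ and that $\alpha p$ lies in this class.
For almost all $\fp$, the identity remains true modulo $\fp$ when each $f^{-\beta}$ is replaced by the polynomial $f^{\alpha p-\beta}$.
The reason is that $\alpha p-\beta$ is a nonnegative integer congruent to $-\beta$ modulo $p$, so the two powers obey the same rule of differentiation.
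\end{remark}

This already gives a criterion, valid for arbitrary singularities, for test ideals and multiplier ideals to agree.
When $\alpha$ is the log canonical threshold, it recovers a result of \cite{Mu2}.

\begin{proposition}
Let $\alpha\in\mathcal A$, and suppose that $\J_\alpha^+f^{-\alpha}$ generates $\CC[x,1/f]f^{-\alpha}$ over the Weyl algebra.
For almost all $\fp$ such that $(p-1)\alpha$ is an integer, we have $\tau(f^t)=\J(f^t)$ whenever $\alpha-1/N\leq t\leq\alpha$.
\end{proposition}

\begin{proof}
Write $f^{-\alpha-B}=\sum P_i(h_if^{-\alpha})$ with $h_i\in\J_\alpha^+$.
Lemma~\ref{plateau: L}, Remark~\ref{reduction: R}, and \eqref{parts: e} give
\[
\J_\alpha^+=C\big(\langle f^{\alpha(p-1)-B}\rangle\big)\subseteq C\big(f^{\alpha(p-1)}\J_\alpha^+\big).
\]
By \eqref{recursion: e}, if $\tau(f^t)\supseteq\J_\alpha^+$, then the same holds with $t$ replaced by $\alpha-(\alpha-t)/p$.
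Starting from $t=\alpha-1/N$, these parameters converge to $\alpha$.
\end{proof}

\section{An isolated singularity}

\begin{setup}\label{isolated: setup}
In the context of Setup~\ref{hypersurface: setup}, suppose that $n\geq2$ and that the hypersurface $f=0$ has an isolated singularity at the origin.
From now on, $S$ is the local ring of affine space at the origin, $\fm$ is its maximal ideal, $D=S\langle\partial_1,\ldots,\partial_n\rangle$, and all ideals are ideals of $S$.
\end{setup}

\subsection{Preliminaries}

Fix a log resolution of $f$ that is an isomorphism over a punctured neighborhood of the origin and on which the strict transform of $f=0$ is smooth.
The \emph{adjoint ideal} $\I$ consists of the $g\in S$ such that $g\,dx/f$ has no pole along any exceptional divisor, where $dx=dx_1\wedge\cdots\wedge dx_n$.
It contains $f$ and a power of $\fm$, and it lies in $\J_1^+$.

By \cite[Theorem~5.3]{Ta}, for almost all $\fp$ the reduction of $\I$ is the smallest ideal $J$ that lies in no minimal prime of $\langle f\rangle$ and satisfies $C(f^{p-1}J)\subseteq J$.
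By \eqref{recursion: e}, the ideal $\tau(f^t)$ has both properties when $t<1$. Hence
\begin{equation}\label{adjoint: e}
C(f^{p-1}\I)\subseteq\I,\qquad\text{and}\qquad\I\subseteq\tau(f^t)\ \text{ for all }t<1.
\end{equation}

\begin{definition}
For $\alpha\in\mathcal A$, set $\J_\alpha^-=\J(f^\alpha)$ if $\alpha<1$, and $\J_1^-=\I$.
Let $W_\alpha=\J_\alpha^+/\J_\alpha^-$, a finite-dimensional vector space.
\end{definition}

For almost all $\fp$, we then have
\begin{equation}\label{sandwich: e}
\tau(f^\alpha)\subseteq\J_\alpha^-\subseteq\tau(f^t)\subseteq\J_\alpha^+\qquad\text{whenever }\alpha-1/N\leq t<\alpha.
\end{equation}

For a class $\gamma\in\frac1N\ZZ/\ZZ$, consider the $D$-module $M_\gamma=S[1/f]f^{-\beta}$, where $\beta\in\gamma$.
It has finite length, so it has a smallest submodule $L_\gamma$ such that $M_\gamma/L_\gamma$ is supported at the origin.

\begin{definition}
Set $H_\gamma=M_\gamma/(L_\gamma+\partial_1M_\gamma+\cdots+\partial_nM_\gamma)$.
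We write $[u]$ for the class in $H_\gamma$ of $u\in M_\gamma$.
\end{definition}

Let $U$ be the complement of $f=0$ in a Milnor ball, let $\mathbb L_\gamma$ be the local system on $U$ of horizontal sections of $M_\gamma$, and let $F$ be the Milnor fiber.

\begin{lemma}\label{milnor: L}
The map $[u]\mapsto u\,dx$ identifies $H_\gamma$ with $H^n(U,\mathbb L_\gamma)$.
This is the cokernel of $T-\zeta$ on $H^{n-1}(F,\CC)$, where $T$ is the monodromy and $\zeta=e^{\pm2\pi i\gamma}$, the sign depending on conventions.
\end{lemma}

\begin{proof}
We use standard facts about regular holonomic modules \cite{HTT}.
By Kashiwara's equivalence, $M_\gamma/L_\gamma$ is a sum of copies of $D/D\fm$.
Their number equals both $\dim H_\gamma$ and $\dim\operatorname{Hom}_D(M_\gamma,D/D\fm)$.
By the Riemann--Hilbert correspondence, the latter is the dimension of the top cohomology of the stalk at the origin of the analytic de Rham complex of $M_\gamma$.
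This cohomology is $H^n(U,\mathbb L_\gamma)$.
It surjects onto $H_\gamma$, by right exactness, so the two are isomorphic.
The last assertion is the Wang sequence of the Milnor fibration, since $H^n(F,\CC)=0$.
\end{proof}

Let $\beta_\gamma$ be the element of $\gamma$ in $[B,B+1)$.
The Bernstein--Sato equation shows that $f^{-\beta_\gamma}$ generates $M_\gamma$.
So the map
\[
S\to H_\gamma,\qquad g\mapsto[gf^{-\beta_\gamma}],
\]
is surjective.
Choose $K$ with $\fm^Kf^{-\beta_\gamma}\subseteq L_\gamma$.
Then $H_\gamma$ is a quotient of the finite-dimensional space $S/\fm^K$, and we use this presentation to reduce $H_\gamma$ modulo $\fp$.
In this way $[gf^{-\beta}]$ is defined modulo $\fp$ for all $g\in S$ and all $\beta\in\gamma$ with $\beta\leq\beta_\gamma$.

\subsection{Test ideals}

\begin{theorem}\label{structure: T}
In the context of Setup~\ref{isolated: setup}, the following holds for almost all $\fp$.
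Let $\alpha\in\mathcal A$, and let $\gamma$ be the class of $\alpha p$. The rule
\[
\Phi_\alpha\big([gf^{-\beta}]\big)=C\big(gf^{\alpha p-\beta}\big)\bmod\J_\alpha^-\qquad(\beta\in\gamma,\ \beta\leq\beta_\gamma)
\]
defines a surjective $p^{-1}$-linear map $\Phi_\alpha\colon H_\gamma\to W_\alpha$.
For such $\beta$ and $0\leq t<1$, the image of $\tau\big(f^{(\alpha p-\beta+t)/p}\big)$ in $W_\alpha$ is
\begin{equation}\label{structure: e}
\Phi_\alpha\big([\tau(f^t)f^{-\beta}]\big).
\end{equation}
In particular, the maps $\Phi_\alpha$ determine all the test ideals of $f$.
\end{theorem}

\begin{proof}
Consider the $p^{-1}$-linear map $\phi(g)=C(gf^{\alpha p-\beta_\gamma})$ on $S$.
By \eqref{recursion: e} and Lemma~\ref{plateau: L}, its image is $\tau(f^{\alpha-\beta_\gamma/p})=\J_\alpha^+$.
We must show that it sends the kernel of $S\to H_\gamma$ into $\J_\alpha^-$.

As $p\nmid N$, we have $\gamma=0$ exactly when $\alpha=1$.
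If $\alpha<1$, let $J=S$ and let $\beta_0$ be the element of $\gamma$ in $(-1,0)$.
If $\alpha=1$, let $J=\I$ and $\beta_0=1$. In both cases
\begin{equation}\label{deep: e}
C(f^{\alpha p-\beta_0}J)\subseteq\J_\alpha^-.
\end{equation}
In the first case this holds because the left side lies in $\tau(f^\alpha)$, and in the second it holds by \eqref{adjoint: e}.

In characteristic zero, $Jf^{-\beta_0}$ generates $M_\gamma$ away from the origin, since there $f$ is a unit or a coordinate.
Hence $L_\gamma\subseteq D\cdot Jf^{-\beta_0}$.
So for each monomial $g$ of degree $K$ we can write
\[
gf^{-\beta_\gamma}=\sum_jP_j(h_jf^{-\beta_0}),\qquad P_j\in D,\ h_j\in J.
\]
By Remark~\ref{reduction: R}, \eqref{parts: e}, and \eqref{deep: e}, it follows that $\phi(\fm^K)\subseteq\J_\alpha^-$ for almost all $\fp$.

The kernel of $S\to H_\gamma$ is spanned by $\fm^K$ and finitely many further elements $g$.
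Each of these satisfies an identity as above, with an additional term $\sum\partial_iu_i$, where $u_i\in M_\gamma$.
As $C$ vanishes on partial derivatives, the same argument gives $\phi(g)\in\J_\alpha^-$.
Thus $\Phi_\alpha$ is well defined and surjective, and \eqref{structure: e} is a restatement of \eqref{recursion: e}.

Finally, Lemma~\ref{plateau: L}, \eqref{sandwich: e}, and \eqref{structure: e} determine $\tau(f^{a/p^e})$ for all $0\leq a<p^e$, by induction on $e$.
Right-constancy and \eqref{skoda: e} then determine every test ideal.
\end{proof}

\section{A multiplicity-free singularity}

Let $\Gamma$ be a finite group of diagonal matrices that fix $f$.
We say that $g\in S$ has \emph{weight} $\chi$ if $\Gamma$ acts on $g\,dx$ through the character $\chi$.
This grades $S$, $W_\alpha$, and $H_\gamma$ by the characters of $\Gamma$.
The grading of $S$ is defined by monomials, so it makes sense modulo $\fp$.

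If $p\nmid|\Gamma|$, then $C$ sends elements of weight $\chi^p$ to elements of weight $\chi$.
So $\Phi_\alpha$ maps $H_{\gamma,\chi^p}$ onto $W_{\alpha,\chi}$, and by \eqref{recursion: e} the test ideals of $f$ are graded.

\begin{setup}\label{free: setup}
In the context of Setup~\ref{isolated: setup}, suppose that on each $\Gamma$-eigenspace of $H^{n-1}(F,\CC)$, the monodromy has a single Jordan block for each of its eigenvalues.
Replace $N$ by a multiple that is divisible by $|\Gamma|$.
\end{setup}

The isomorphisms in Lemma~\ref{milnor: L} are $\Gamma$-equivariant, so the hypothesis gives
\[
\dim H_{\gamma,\chi}\leq1\qquad\text{for all }\gamma\text{ and }\chi.
\]

\subsection{$F$-jumping exponents}

A \emph{state} is a pair $\sigma=(\alpha,\chi)$ such that $W_\sigma=W_{\alpha,\chi}$ is nonzero.
Fix a state $\sigma$ and a unit $c$ modulo $N$, and let $\gamma$ be the class of $c\alpha$.

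Theorem~\ref{structure: T}, applied to one $\fp$ with $p\equiv c\bmod N$, shows that $H_{\gamma,\chi^c}$ and $W_\sigma$ are lines.
It follows that $\Phi_\alpha$ maps the first bijectively onto the second for almost all such $\fp$.
If $\beta\leq0$, then $\Phi_\alpha$ vanishes on $[Sf^{-\beta}]$, by \eqref{sandwich: e}.
So in that case $[Sf^{-\beta}]$ has no component of weight $\chi^c$.
The following definition therefore makes sense. It takes place entirely in characteristic zero.

\begin{definition}\label{rule: D}
Let $\beta=\beta_c(\sigma)$ be the least element of $\gamma$ for which the linear form
\[
\ell\colon S\to H_{\gamma,\chi^c},\qquad g\mapsto\text{the component of weight $\chi^c$ of }[gf^{-\beta}],
\]
is nonzero. Thus $0<\beta\leq\beta_\gamma$.
The \emph{successor} $\sigma'$ of $\sigma$, which also depends on $c$, is defined as follows.
\begin{enumerate}
\item If $\ell(\I)\neq0$, then $\sigma'$ is a new symbol $*$.
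\item Otherwise $\sigma'=(\alpha',\chi^c)$, where $\alpha'\in\mathcal A$ is maximal with $\ell(\J_{\alpha'}^+)\neq0$.
\end{enumerate}
\end{definition}

In the second case $\ell$ vanishes on $\J_{\alpha'}^-$, so $\sigma'$ is a state.
For each state $\sigma=(\alpha,\chi)$, choose $g_\sigma\in\J_\alpha^+$ of weight $\chi$ whose class spans $W_\sigma$.

\begin{theorem}\label{uniform: T}
In the context of Setup~\ref{free: setup}, the following holds for almost all $\fp$ with $p\equiv c\bmod N$.
Let the numbers $\lambda_\sigma$ be the unique solution of the linear system
\begin{equation}\label{system: e}
\lambda_*=1,\qquad\lambda_\sigma=\alpha-\frac{\beta_c(\sigma)-\lambda_{\sigma'}}{p}\quad\text{for each state }\sigma=(\alpha,\chi).
\end{equation}
These numbers are exactly the $F$-jumping exponents of $f$ at the origin in $(0,1]$.
Moreover, if $\alpha\in\mathcal A$ and $\alpha-1/N\leq t<\alpha$, then
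\begin{equation}\label{ideals: e}
\tau(f^t)=\J_\alpha^-+\big\langle g_\sigma:\sigma=(\alpha,\chi)\text{ is a state and }\lambda_\sigma>t\big\rangle.
\end{equation}
\end{theorem}

\begin{proof}
The system has a unique solution, because it is the fixed point equation of a contraction.

For $t\geq\alpha-1/N$, the image of $\tau(f^t)$ in $W_\alpha$ is graded, so it is a sum of some of the lines $W_\sigma$.
Define $\lambda_\sigma$ by the condition that $W_\sigma$ occurs in this sum exactly when $t<\lambda_\sigma$, and set $\lambda_*=1$.
By Lemma~\ref{plateau: L} and \eqref{sandwich: e}, we have $\alpha-B/p<\lambda_\sigma\leq\alpha$.
These numbers satisfy \eqref{ideals: e} and are the $F$-jumping exponents in $(0,1]$.
It remains to prove \eqref{system: e}.

Fix $\sigma=(\alpha,\chi)$, and let $\gamma$, $\beta$, and $\ell$ be as in Definition~\ref{rule: D}.
We claim that for $0\leq t<1$,
\begin{equation}\label{claim: e}
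\ell(\tau(f^t))\neq0\iff t<\lambda_{\sigma'}.
\end{equation}
If $\sigma'=*$, this follows from \eqref{adjoint: e}.
Otherwise $\ell$ is nonzero on $\J_{\alpha'}^+$, vanishes on $\J_{\alpha'}^-$, and induces a form on $W_{\alpha'}$ that vanishes on every graded piece except $W_{\sigma'}$.
The claim then follows from \eqref{sandwich: e} and the definition of $\lambda_{\sigma'}$.

Now let $\beta_1\in\gamma$ with $\beta_1\leq\beta_\gamma$, and let $0\leq t<1$.
By \eqref{structure: e}, the line $W_\sigma$ occurs at the parameter $(\alpha p-\beta_1+t)/p$ exactly when $[\tau(f^t)f^{-\beta_1}]$ has a nonzero component of weight $\chi^c$.
There are three cases.
\begin{itemize}
\item If $\beta_1<\beta$, this never happens, by the minimality of $\beta$.
\item If $\beta_1>\beta$, it always happens, because $f\in\tau(f^t)$.
\item If $\beta_1=\beta$, it happens exactly when $t<\lambda_{\sigma'}$, by \eqref{claim: e}.
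\end{itemize}
Hence $p\lambda_\sigma=\alpha p-\beta+\lambda_{\sigma'}$, which is \eqref{system: e}.
\end{proof}

\begin{remark}
For fixed $c$, the $\lambda_\sigma$ are the values at $p$ of fixed rational functions.
So their order, and with it the chain of ideals \eqref{ideals: e}, is independent of $p\gg0$ in the class $c$.

The invariants $\nu$ are uniform as well.
Let $\fb$ be a fixed proper ideal containing $f$.
Which ideals of the chain lie in $\fb$ does not depend on $\fp$, for almost all $\fp$.
So the $F$-threshold of $f$ with respect to $\fb$ is one fixed $\lambda_\sigma$, where possibly $\sigma=*$.
As $\nu(f,\fb,p^e)=\up{p^e\lambda_\sigma}-1$ \cite[Section~1]{MTW}, iterating \eqref{system: e} expresses $\nu(f,\fb,p^e)$ as a polynomial in $p$ that depends only on $\fb$, $e$, and $c$.
\end{remark}

\subsection{Multiplier ideals}

The next lemma is a standard residue computation (cf.\ \cite{Va}). It holds for every isolated singularity.

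\begin{lemma}\label{residue: L}
If $g\in\J_\alpha^+$ and $g\notin\J_\alpha^-$, then $[gf^{-\alpha}]\neq0$.
\end{lemma}

\begin{proof}
Let $\omega$ be the pullback of the multivalued form $gf^{-\alpha}dx$ to the log resolution.
Since $g\in\J_\alpha^+$, it has order at least $-1$ along every divisor.
Since $g\notin\J_\alpha^-$, it has order exactly $-1$ along some exceptional divisor.

Consider the components $Z$ of intersections of divisors of order $-1$, at least one of them exceptional, along which the iterated residue $\eta$ of $\omega$ is nonzero.
Choose $Z$ of minimal dimension. It is smooth and projective.
Let $Z^\circ\subseteq Z$ be the complement of the remaining divisors lying over $f=0$.

By minimality, $\eta$ has order greater than $-1$ along the boundary of $Z^\circ$.
So on a finite \'etale cover of $Z^\circ$ where $\eta$ is single-valued, it extends to a nonzero holomorphic form of top degree on a smooth compactification.
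By Hodge theory, such a form is not exact on any dense Zariski open subset.
Hence $\eta$ has a nonzero integral over some twisted cycle in $Z^\circ$.
By Leray's residue formula, $\omega$ has a nonzero integral over the tube around this cycle, which is a twisted cycle in $U$.
Now apply Lemma~\ref{milnor: L}.
\end{proof}

\begin{theorem}\label{multiplier: T}
In the context of Setup~\ref{free: setup}, for almost all $\fp$ with $p\equiv1\bmod N$, we have $\tau(f^t)=\J(f^t)$ at the origin for every $t\geq0$.
\end{theorem}

\begin{proof}
Take $c=1$, and let $\sigma=(\alpha,\chi)$ be a state.
By Lemma~\ref{residue: L}, $[g_\sigma f^{-\alpha}]\neq0$.
Since $\beta_1(\sigma)$ is positive and congruent to $\alpha\in(0,1]$ modulo $\ZZ$, it follows that $\beta_1(\sigma)=\alpha$ and $\ell(\J_\alpha^+)\neq0$.
As $\lambda_\sigma\leq\alpha$, \eqref{system: e} gives $\lambda_{\sigma'}\leq\alpha$.

If $\sigma'=*$, this forces $\alpha=1$, and then $\lambda_\sigma=1$.
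Otherwise $\alpha'\geq\alpha$ and $\alpha'-1/N<\lambda_{\sigma'}\leq\alpha$, so $\sigma'=\sigma$.
Then \eqref{system: e} gives $\lambda_\sigma=\alpha$.

By \eqref{ideals: e}, the theorem holds for $t<1$.
Both families of ideals are multiplied by $f$ when $t$ increases by $1$.
\end{proof}

\subsection{Examples}\label{examples: SS}

Suppose that $f$ is semi-quasi-homogeneous, with principal part of weighted degree $1$.
For a monomial $g$, let $w(g)$ be the weighted degree of $g\,dx$.
The following facts are classical (cf.\ \cite{Va}).
For $t<1$, the ideal $\J(f^t)$ is generated by the monomials with $w(g)>t$, and $\I$ is generated by those with $w(g)>1$.
The class $[gf^{-\beta}]$ vanishes if $w(g)>\beta$.
It is nonzero if $w(g)=\beta$ and $g$ belongs to a monomial basis of the Milnor algebra of the principal part.

\begin{example}
Let $f=x_1^{d_1}+\cdots+x_n^{d_n}$ with all $d_i\geq2$, and let $\Gamma$ be the group of all diagonal matrices fixing $f$.
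The $\Gamma$-eigenspaces of $H^{n-1}(F,\CC)$ are lines, so Setup~\ref{free: setup} applies.

The states correspond to the vectors $u$ of positive integers with $\sum u_i/d_i\leq1$, and $\alpha=\sum u_i/d_i$.
Let $v_i$ be the least positive residue of $pu_i$ modulo $d_i$.
Then $\beta_c(u)=\sum v_i/d_i$.
The successor of $u$ is $v$ if this sum is at most $1$, and is $*$ otherwise.
Solving \eqref{system: e} gives the formulas of \cite[Section~5]{HTW2}.
\end{example}

\begin{example}
Let $f=x^5+y^4+x^3y^2$, with $\Gamma$ trivial and $N=20$.
The twelve eigenvalues of the monodromy are distinct.
The states are the numbers $k/20$ with $k$ in
\[
\Sigma=\{9,13,14,17,18,19\},
\]
represented by $1,x,y,x^2,xy,y^2$.
Applying the divergence of the weighted Euler field to $f^{-11/20}$ gives
\[
[f^{-11/20}]=-\tfrac{11}{20}\,[x^3y^2f^{-31/20}]\neq0.
\]
The other transitions are read off from the weights.
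If $l$ is the least positive residue of $kp$ modulo $20$, then for $p\gg0$,
\[
\lambda_k=\frac k{20}-\frac1p\cdot
\begin{cases}
l/20-\lambda_l&\text{if }l\in\Sigma,\\
11/20-\lambda_9&\text{if }l=11,\\
l/20&\text{otherwise.}
\end{cases}
\]
For instance, if $p\equiv19\bmod20$, then the $F$-jumping exponents in $(0,1)$ are
\[
\frac{9p-11}{20(p-1)},\quad\frac{13p-7}{20p},\quad\frac{7p-3}{10p},\quad\frac{17p-3}{20p},\quad\frac{9p-1}{10p},\quad\frac{19p-1}{20p}.
\]
The corresponding test ideals are $\fm$, $\langle x^2,y\rangle$, $\fm^2$, $\langle x^3,xy,y^2\rangle$, $\langle x^3,x^2y,y^2\rangle$, and $\fm^3$.
The first exponent is the $F$-pure threshold found in \cite[Section~4]{MTW}.
\end{example}

\begin{example}
With $\Gamma$ trivial, Setup~\ref{free: setup} applies whenever the characteristic polynomial of the monodromy is squarefree.
This is a topological condition.
It holds for every deformation of $x_1^{d_1}+\cdots+x_n^{d_n}$ by terms of higher weight when the $d_i$ are pairwise coprime, and for every plane branch with one Puiseux pair.
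It also holds for the Newton degenerate branch $(y^2-x^3)^2-x^5y$, whose characteristic polynomial is the product of the $12$th and $26$th cyclotomic polynomials.
\end{example}

\begin{remark}\label{elliptic: R}
The hypothesis of Theorem~\ref{D} cannot be dropped, and the finite ambiguity in Theorem~\ref{A} cannot be removed by congruence conditions.
Let $f$ be a cubic form over $\QQ$ that defines an elliptic curve without complex multiplication.
Here $H_0$ has dimension two and $W_1$ has dimension one.
The $F$-pure threshold is $1$ at the ordinary primes and $1-1/p$ at the supersingular primes \cite{BS}.
The supersingular primes form an infinite set \cite{El} of density zero \cite{Se}, so they cannot be described by congruences.
\end{remark}

\end{document}
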